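\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ku}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
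\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Quantum doubles and the Chevalley property]{Cohomology of quantum doubles and finite tensor categories with the Chevalley property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quantum double of a finite Nichols algebra in any braided fusion category of characteristic zero has a reduced cohomology ring, concentrated in even degrees.

We deduce that every finite tensor category with the Chevalley property is the category of comodules over a Nichols algebra in the center of a fusion category. This proves the conjecture of Etingof, Gelaki, Nikshych and Ostrik on generation by objects of length two.
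\end{abstract}

\maketitle

\section{Introduction}

A Nichols algebra is in perfect duality with the Nichols algebra of the dual object. The canonical element of this pairing gives an $R$-matrix on the highest weight modules of the quantum double. Angiono and Yamane \cite{AY} constructed it for arbitrary braidings of diagonal type, and factorized it along the root system in the finite-dimensional case. Here the same $R$-matrix is used as a constraint. It restricts the extensions between highest weight modules, and through them the defining relations of the Nichols algebra.

The problem we have in view concerns finite tensor categories in characteristic zero. Etingof, Gelaki, Nikshych and Ostrik conjectured that the pointed ones are tensor generated by objects of length two \cite[Conjecture 5.11.10]{EGNO}. For categories with a fiber functor this is the conjecture of Andruskiewitsch and Schneider \cite{AS}; see \cite{An} for abelian groups, \cite{AHV} for odd dimension and \cite{AGu} for recent non-abelian cases. Without a fiber functor it has been proved when the group of invertible objects is abelian, by Huang, Liu, Yang and Ye \cite{HLYY}, after \cite{AGa}. The underlying question, whether finite pre-Nichols algebras are Nichols algebras, makes sense in every braided fusion category. Meir \cite{Me} showed that it is equivalent to a rigidity property, and Li \cite{Li} recently answered it for three families of categories related to $SU(2)$. These proofs go through a classification, or strong restrictions on the possible Nichols algebras.

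We answer the question in all braided fusion categories (Theorem \ref{thm:connected}) and prove the conjecture (Corollary \ref{coro:egno}). More precisely, let $\cC$ be a finite tensor category with the \emph{Chevalley property}, meaning that its semisimple objects form a tensor subcategory $\cC_0$. Then $\cC$ is tensor equivalent to the category of comodules in $\cC_0$ over a Nichols algebra in the center of $\cC_0$ (Theorem \ref{thm:chevalley}). We assume neither a fiber functor nor integrality of dimensions, and use no classification.

\medskip

These results come from a statement about quantum doubles: their cohomology rings have no nilpotent elements, and so vanish in odd degrees (Theorem \ref{thm:parity}). For small quantum groups, under restrictions on the order of the root of unity, this follows from the computations of \cite{GK,BNPP}. Our statement applies in particular to all the finite-dimensional doubles of \cite{AY}.

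The proof combines several known methods. To grade the double we use Frobenius weights as in \cite{BGS}, applied to the perverse sheaves of Kapranov and Schechtman \cite{KS1,KS2}, which go back to \cite{BFS}. The model for the resulting Koszul property is \cite{AJS}. Ocneanu rigidity was used to put extra structure on braid group representations by Godfard \cite{Go}. The $R$-matrix then provides two things for the Yoneda algebra. One is a polynomial identity, by a count in the manner of Regev \cite{Re}. The other is a trace, to which we apply an argument of Lenzing \cite{Le}. Compare \cite{SZ} for regular Noetherian algebras with a polynomial identity. The removal of the associator in the last step follows \cite{EG,AAM}, where the necessary vanishing of cohomology is a hypothesis.

\medskip

Section \ref{sec:prelim} collects the facts we need on highest weight modules and perverse sheaves. In Section \ref{sec:weights} we construct the grading and express the cohomology of the double through that of the Nichols algebra. Section \ref{sec:reduced}, which is independent of the previous ones, treats braided finite tensor categories with a Koszul principal block. Section \ref{sec:main} contains the main theorems.

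\subsection*{Notation}
The field $\ku$ is algebraically closed of characteristic zero. We follow \cite{EGNO} for tensor categories. Throughout, $\cV$ is a braided fusion category with braiding $c$.

A \emph{graded bialgebra} is a bialgebra $Q=\bigoplus_{n\geq0}Q_n$ with $Q_0=\one$ and each $Q_n$ in the ambient category. It has an antipode $\cS$, and is \emph{finite} if $Q_n=0$ for large $n$. It is \emph{pre-Nichols} if $Q_1$ generates it. The Nichols algebra $\cB(V)$ is the pre-Nichols algebra with $Q_1=V$ and no primitives in higher degree.

For a module, respectively a comodule, $N$ we write $\Tor_i^Q(N)=\Tor_i^Q(\one,N)$ and $\Cotor^i_Q(N)=\Cotor^i_Q(\one,N)$. These are objects of the ambient category, computed by the bar and cobar complexes. If $B=\cB(V)=T(V)/I$, then
\begin{equation}\label{eq:low}
\Tor_2^B(\one)=I/(VI+IV),\qquad \Cotor_B^0(\one)=\one,\qquad \Cotor_B^1(\one)=V.
\end{equation}

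\section{Preliminaries}\label{sec:prelim}

In this section and the next, $B=\cB(V)$ is a finite Nichols algebra in $\cV$.

\subsection{Highest weight modules over the quantum double}

Let $\cZ$ be the category of Yetter-Drinfeld modules over $B$ in $\cV$ \cite{Be}. It is a braided finite tensor category. The Hopf pairing turns the coaction of $B$ into an action of $\cB(V^*)$, and the braiding of $\cZ$ is $c$ composed with the action of the canonical element. If $\cV$ is the category of Yetter-Drinfeld modules over a finite group $G$, then $\cZ$ is the category of modules over the quantum double of $B\#\ku G$.

Let $\cO$ be the category of $\Z$-graded objects of $\cZ$, with shift $N\mapsto N\sh1$. Simple and projective objects of $\cZ$ admit gradings, and
$$\Ext^i_\cZ(N,N')=\bigoplus_m\Ext^i_\cO(N,N'\sh m).$$
We recall the usual consequences of the triangular decomposition, see \cite{BT}.

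Let $\lambda$ be a simple object of $\cV$ placed in some degree $|\lambda|\in\Z$. The Verma module $M(\lambda)$ is induced from the trivial comodule $\lambda$, and $W(\lambda)$ is coinduced from the trivial module $\lambda$. Both live in degrees $\geq|\lambda|$. The head $L(\lambda)$ of $M(\lambda)$ is the socle of $W(\lambda)$, and these are the simple objects of $\cO$. By adjunction,
\begin{equation}\label{eq:shapiro}
\begin{aligned}
\Ext^i_\cO(N,W(\lambda))&=\Hom(\Tor_i^B(N),\lambda),\\
\Ext^i_\cO(M(\lambda),N)&=\Hom(\lambda,\Cotor_B^i(N)).
\end{aligned}
\end{equation}

A projective object $P$ is free over $B$, and an injective one is cofree. If $P^{\leq m}$ is the submodule generated in degrees $\leq m$, then
$$P^{\leq m}/P^{\leq m-1}=\bigoplus_{|\lambda|=m}M(\lambda)\ot\Hom(P,W(\lambda))^*.$$
Filtering a projective resolution of $N$ in this way gives a spectral sequence
\begin{equation}\label{eq:ss}
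\bigoplus_\lambda\bigoplus_{i+j=n}\Ext^i_\cO(N,W(\lambda))\ot\Ext^j_\cO(M(\lambda),N')\ \Longrightarrow\ \Ext^n_\cO(N,N'),
\end{equation}
with finitely many terms for each $n$.

Let $\cO_{\geq m}$ consist of the objects living in degrees $\geq m$. The objects $P/P^{\leq0}$ are free over $B$, and they are projective generators of $\cO_{\geq1}$. By \eqref{eq:shapiro}, they have no higher extensions in $\cO$ with objects of $\cO_{\geq1}$. Hence $\cO_{\geq1}$ has the same $\Ext$ groups as $\cO$, and \eqref{eq:ss} can be formed inside it. Dually, its injective objects are cofree. In $\cO_{\geq|\lambda|}$, the objects $M(\lambda)$ and $W(\lambda)$ are the projective cover and the injective hull of $L(\lambda)$.

\subsection{Bialgebras and perverse sheaves}

Let $\cV[x]$ be the category of objects of $\cV$ graded by the monomials $1,x$, with tensor product truncated by $x^2=0$. Define $\cV[x,y]$ likewise, with $x^2=y^2=0$. Below, $\cU$ is one of the semisimple braided categories $\cV$, $\cV[x]$, $\cV[x,y]$.

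Let $X_n$ be the $n$-th symmetric power of the affine line, stratified by multiplicities, and let $j$ be the inclusion of the open stratum. We write $\Perv(X_n)$ for the perverse sheaves on $X_n(\mathbb C)$ constructible for this stratification, and $\delta$ for the constant perverse sheaf on the small diagonal. A sheaf with values in $\cU$ is a sum $\bigoplus_\lambda\lambda\ot F_\lambda$ over the simple objects. Properties of sheaves refer to the components $F_\lambda$.

Restriction to divisors with $m$ points in a disc around $0$ and $n$ points in a disc around $1$ gives an exact functor
$$\nabla_{m,n}:\Perv(X_{m+n})\to\Perv(X_m\times X_n),\qquad m,n>0.$$
Iterating, we get a functor $\nabla_t$ for each parenthesized sequence $t$ of positive integers. Moving the discs along a parenthesized braid $\beta:t\to t'$ gives an isomorphism $\nabla_\beta:\nabla_t\to\nabla_{t'}$, the permutation of factors being understood. A family $(F_n)$ of sheaves with values in $\cU$ is \emph{factorizable} if it is equipped with isomorphisms $\nabla_{m,n}F_{m+n}\simeq F_m\boxtimes F_n$ under which every $\nabla_\beta$ becomes the action of $\beta$ in $\cU$.

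Let $\mathfrak B$ be the linear braided category generated by the components $a_1,a_2,\dots$ of a universal graded bialgebra, and $\mathfrak B_n$ its part of total degree $n$.

\begin{theorem}\label{thm:KS}\cite[Theorems 3.3.1, 3.3.3]{KS1}, \cite[Theorem 1.3]{KS2}
The category $\Perv(X_n)$ is equivalent to that of linear functors from $\mathfrak B_n$ to finite-dimensional vector spaces. For a graded bialgebra $Q$ in $\cU$, let $F_n(Q)$ be the sheaf of the functor $a_{n_1}\ot\cdots\ot a_{n_r}\mapsto Q_{n_1}\ot\cdots\ot Q_{n_r}$.
\begin{enumerate}
\item $Q\mapsto(F_n(Q))$ is an equivalence from graded bialgebras to factorizable families.
\item $F_n(T(U))$ and $F_n(\cB(U))$ are the extensions $j_!$ and $j_{!*}$ of the local system $U^{\ot n}$, twisted by the sign and shifted by $n$.
\item The stalk of $F_n(Q)$ at the origin is the degree $n$ part of the bar complex of $Q$. Dually, the costalk is given by the cobar complex. Thus
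\begin{align*}
\Hom(F_n(Q),\lambda\ot\delta[i])&=\Hom(\Tor^Q_{i+1}(\one)_n,\lambda),\\
\Hom(\lambda\ot\delta,F_n(Q)[i])&=\Hom(\lambda,\Cotor_Q^{i+1}(\one)_n).
\end{align*}
\end{enumerate}
In particular, the quotients and the subobjects of $F_n(Q)$ supported on the small diagonal correspond to the indecomposables and the primitives of $Q_n$. \qed
\end{theorem}

By bosonization \cite{Be}, $N\mapsto(\one\oplus Nx)\#B$ identifies $\cO_{\geq1}$ with the category of graded bialgebras in $\cV[x]$ whose $1$-component is $B$. We write $F_n(N)$ for the $x$-component of the corresponding sheaf; it is exact in $N$. The $x$-component of the bar complex is the two-sided bar complex of the bimodule $N\ot B$, shifted by one, and dually. Therefore
\begin{equation}\label{eq:stalk}
\begin{aligned}
\Hom(F_n(N),\lambda\ot\delta[i])&=\Hom(\Tor^B_i(N)_n,\lambda),\\
\Hom(\lambda\ot\delta,F_n(N)[i])&=\Hom(\lambda,\Cotor_B^i(N)_n).
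\end{aligned}
\end{equation}

\subsection{Rigidity of braided fusion categories}

\begin{theorem}\label{thm:fusion}\leavevmode
\begin{enumerate}
\item \cite[Section 2.7]{ENO1} The Davydov-Yetter cohomology of a fusion category vanishes in positive degrees. There are finitely many braided fusion categories with given fusion rules, and they are defined over number fields.
\item \cite{EP} A semisimple braided monoidal category with the fusion rules of a fusion category is rigid.
\item \cite{Go} The representations of braid groups defined by a braided fusion category are semisimple. \qed
\end{enumerate}
\end{theorem}

\section{Frobenius weights on highest weight modules}\label{sec:weights}

Our goal is Theorem \ref{thm:koszul}, which is insensitive to extensions of algebraically closed fields. By Theorem \ref{thm:fusion} (1) we may therefore take $\ku=\overline{\Q}_\ell$, where $\ell$ is chosen so that the associativity and braiding matrices of $\cV$ and their inverses are $\ell$-integral. We fix an isomorphism $\ku\simeq\mathbb C$, and use it to define absolute values and weights.

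\subsection{The Galois action on bialgebras}

Call a local system \emph{integral} if its monodromy preserves a lattice over the integers of a finite extension of $\Q_\ell$. This property is stable under subquotients and extensions, and holds for the local systems $U^{\ot n}$. Let $\cP_n\subset\Perv(X_n)$ consist of the subquotients of the sheaves $j_!\mathcal L[n]$ with $\mathcal L$ integral. Its objects are \'etale perverse sheaves on $X_n$ over $\overline\Q$ \cite[6.1.2]{BBD}.

\begin{lemma}\label{lem:integral}
For each graded bialgebra $Q$ in $\cU$, the sheaf $F_n(Q)$ lies in $\cP_n$.
\end{lemma}
\begin{proof}
Extend scalars to $\ku[[\eps]]$. Give objects an auxiliary grading, equal on $Q$ to the given one, and multiply the braiding between auxiliary degrees $a,b$ by $(1+\eps)^{ab}$. The axioms of a coalgebra do not involve the braiding. So the coproduct of $Q$ makes the free algebra $H=T(Q_{>0})$ a bialgebra for the new braiding, and $Q$ is a quotient of $H/\eps H$.

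We claim that $H$ is generated by primitives once $\eps$ is inverted. Assume this in degrees less than $m$. Put $\Theta=(\cS^2\ot\cS^2)c^2$. Both the product and the coproduct intertwine $\Theta$ with $\cS^2$, so $\cS^2$ acts on a product of primitives through the full twist. Hence the eigenvalues of $\Theta$ on $H_i\ot H_{m-i}$, $0<i<m$, have the form $\zeta(1+\eps)^a$ with $\zeta\in\ku$ and $a>0$. In particular they differ from $1$. The same holds for $\cS^2$ on the decomposable part $D$ of $H_m$, whereas $\cS^2=\id$ on $H_m/D$. Thus $H_m=D\oplus\ker(\cS^2-\id)$, and the second summand is primitive. This proves the claim.

Let $P_m\subset H_m$ be the primitives over $\ku[[\eps]]$, and $H'=T(\bigoplus_{m\leq n}P_m)$. The map $H'\to H$ has torsion cokernel in degrees $\leq n$, and $H$ has no torsion. So the functor on $\mathfrak B_n$ defined by $H$ is a subquotient of the one defined by $H'$.

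Now put $U=\one\oplus\bigoplus_{m\leq n}P_m$ in degree one, keeping the auxiliary degrees, and let $u$ be the generator corresponding to $\one$. The maps $P_m\to(\ad u)^{m-1}P_m$ embed $H'$ in $T(U)$ as a graded sub-bialgebra. By the Artin-Rees lemma, $F_n(Q)$ is then a subquotient of the sheaf defined by $T(U)/\eps^b$ for large $b$. That sheaf is an iterated extension of copies of $F_n(T(U/\eps U))$, and Theorem \ref{thm:KS} (2) applies.
\end{proof}

Each $\sigma\in\Gamma=\operatorname{Gal}(\overline\Q/\Q)$ gives an autoequivalence $\sigma^*$ of $\cP_n$, with $\sigma^*\delta=\delta$. The sheaf $\nabla_{m,n}F$ is the sheaf of nearby cycles at $z=0$ of the pullback of $F$ along
\begin{equation}\label{eq:pi}
X_m\times X_n\times\mathbb G_m\to X_{m+n},\qquad (D,D',z)\mapsto zD\sqcup(1+zD').
\end{equation}
As this map is defined over $\Q$, we obtain isomorphisms $\tau_t:\nabla_t\sigma^*\to\sigma^*\nabla_t$.

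If all the entries of $t$ are $1$, then $\nabla_t$ is the fiber functor at the standard tangential base point of the configuration space attached to $t$. Profinite parenthesized braids are the \'etale paths between these points, so $\Gamma$ acts on them. This action commutes with the cabling of strands \cite{Dr,IM}; see \cite{Ho} for the formulation with operads. We denote it by $\beta\mapsto\beta^\sigma$, normalized so that
\begin{equation}\label{eq:galois}
\tau_{t'}\circ\nabla_\beta=\sigma^*(\nabla_{\beta^\sigma})\circ\tau_t
\end{equation}
when all the entries of $t$ are $1$. On $\cP_n$, the isomorphisms $\nabla_\beta$ extend to profinite braids by continuity.

\begin{lemma}\label{lem:galois}
Equation \eqref{eq:galois} holds on $\cP_n$ for every $t$.
\end{lemma}
\begin{proof}
Both sides are natural transformations between exact functors, so it suffices to compare them on $j_!\mathcal L[n]$. The functors involved preserve extension by zero from the open stratum. Hence the two morphisms agree if they agree at one tangential base point, that is, after applying further functors $\nabla$ until all the entries are $1$. This replaces $\beta$ and $\beta^\sigma$ by their cablings, for which \eqref{eq:galois} holds.
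\end{proof}

Following \cite{Dr}, let $\cU^\sigma$ be the braided category with the objects and the tensor product of $\cU$, in which $\beta$ acts as $\beta^\sigma$ does in $\cU$. By Lemma \ref{lem:galois}, $\sigma^*$ takes factorizable families in $\cU$ to factorizable families in $\cU^\sigma$.

By Theorem \ref{thm:fusion} (1) and (2), the categories $\cV^\sigma$ fall into finitely many classes under equivalences that are the identity on objects, and $\Gamma$ permutes these classes. So there is an integer $a>0$ such that, whenever $\sigma$ is an $a$-th power, the identity functor has a braided tensor structure $J:\cV^\sigma\to\cV$. Here $J$ is an automorphism of the functor $\ot$. For such a pair $(\sigma,J)$, Theorem \ref{thm:KS} (1) gives an autoequivalence $\Phi$ of the category of graded bialgebras in $\cU$, with
$$F_n(\Phi Q)=\sigma^*F_n(Q).$$
It commutes with the evident functors between $\cV$, $\cV[x]$ and $\cV[x,y]$. It preserves Nichols algebras, by the last sentence of Theorem \ref{thm:KS}.

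\subsection{Purity}

Fix $n_0\geq3$. In this subsection all degrees are at most $n_0$. Only finitely many simple perverse sheaves will occur, and they do not depend on $\sigma$. For almost all primes $p$, the triangulated categories they generate over $\overline\Q$ are identified with the corresponding ones over $\overline{\mathbb F}_p$, compatibly with the perverse $t$-structure, with the finitely many operations that we use, and with the decomposition group \cite[6.1.8--6.1.10]{BBD}. Choose such a $p$, and let $\sigma$ be a sufficiently divisible power of a geometric Frobenius element at $p$. An isomorphism $\sigma^*F\simeq F$ is then a Weil structure over a finite field $\mathbb F_q$.

We use the following facts. Every Weil perverse sheaf is mixed, with real weights \cite[Corollaire VII.8]{La}. It has a weight filtration, whose graded pieces are geometrically semisimple \cite[5.3.5, 5.3.8]{BBD}, \cite{KW}. By Gabber's theorem \cite[5.1.2]{BB}, nearby cycles preserve purity when their monodromy is semisimple. Unless stated otherwise, $\delta$ has weight $0$.

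\begin{lemma}\label{lem:pure}
Let $F$ be a subquotient of some $F_n(Q)$, with a Weil structure.
\begin{enumerate}
\item If $F$ is pure of weight $0$, then $\Hom(F,\delta[i])$ and $\Hom(\delta,F[i])$ are pure of weight $i$.
\item If $F$ is pure, then each $\nabla_{m,n-m}F$ is pure of the same weight.
\item If every $\nabla_{m,n-m}F$ is pure of weight $0$, and $\delta$ is neither a subobject nor a quotient of $F$, then $F$ is pure of weight $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The strata are cones, so the stalk of $F$ at the origin is $R\Gamma(X_n,F)$. As a stalk it has weights $\leq0$, and as a direct image it has weights $\geq0$. The restriction of $F$ to the small diagonal is constant, so the first assertion follows. The second is its Verdier dual.

(2) The map \eqref{eq:pi} is smooth where the two divisors are disjoint. The monodromy in $z$ rotates both discs. It is the composite of the rotation of the whole plane with the inverse of the full twist of the two discs. The former is an automorphism of the identity functor of $\Perv(X_n)$, hence a scalar on each geometrically simple summand of $F$. The latter is induced by $c^2$, which is semisimple by Theorem \ref{thm:fusion} (3). Now apply Gabber's theorem.

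(3) By (2), all the functors $\nabla_{m,n-m}$ kill the graded pieces of $F$ of non-zero weight. These pieces are therefore multiples of $\delta$. A negative lowest weight would give a subobject $\delta$, and a positive highest weight a quotient $\delta$.
\end{proof}

An isomorphism $\Phi Q\simeq Q$ gives Weil structures on the sheaves $F_n=F_n(Q)$, and isomorphisms of Weil sheaves
\begin{equation}\label{eq:weil}
\nabla_{m,n}F_{m+n,\nu}\simeq\bigoplus_{\lambda,\mu}\Hom(\nu,\lambda\ot\mu)\ot F_{m,\lambda}\boxtimes F_{n,\mu},
\end{equation}
where Frobenius acts on the spaces $\Hom(\nu,\lambda\ot\mu)$ through $J$.

\begin{lemma}\label{lem:J}
One can choose $J$ so that these spaces are pure of weight $0$.
\end{lemma}
\begin{proof}
Let $w$ be the endomorphism of the functor $\ot$ acting on each generalized eigenspace of $J$ by its weight. Let $U$ be the sum of the simple objects of $\cV$, and choose $\Phi\cB(U)\simeq\cB(U)$ so that $F_1$ has weight $0$.

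The sheaf $F_3$ is geometrically semisimple, by Theorems \ref{thm:KS} (2) and \ref{thm:fusion} (3). So it is the direct sum of its pure parts. Consider the endomorphism of $F_3$ multiplying each part by its weight. By \eqref{eq:weil} and Lemma \ref{lem:pure} (2), it induces
$$w_{U\ot U,U}+w_{U,U}\ot\id\qquad\text{and}\qquad w_{U,U\ot U}+\id\ot w_{U,U}$$
on $\nabla_{(11)1}F_3$ and $\nabla_{1(11)}F_3$. The associator comes from an isomorphism between these two functors, so it intertwines the two endomorphisms. Thus $w$ is a Davydov-Yetter $2$-cocycle.

By Theorem \ref{thm:fusion} (1), $w$ acts on $\Hom(\nu,\lambda\ot\mu)$ as $f_\nu-f_\lambda-f_\mu$ for some scalars $f_\lambda$. We may replace these by their real parts. Changing $J$ by the automorphism $q^{f/2}$ of the identity functor, or by its inverse, makes $w$ zero.
\end{proof}

Fix such a $J$, and an isomorphism $\Phi B\simeq B$ for which $F_1(B)$ has weight $0$. Then $\Phi$ induces a linear autoequivalence of $\cO_{\geq1}$, with $F_n(\Phi N)=\sigma^*F_n(N)$. The first non-zero sheaf of $L(\lambda)$ is $F_{|\lambda|}=\lambda\ot\delta$, so $\Phi L(\lambda)\simeq L(\lambda)$. Choose this isomorphism so that $\lambda\ot\delta$ has weight $0$. It extends uniquely to $M(\lambda)$ and $W(\lambda)$, and $\Phi$ acts on the $\Ext$ groups between all these objects.

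\begin{prop}\label{prop:pure}
For $1\leq|\lambda|,|\mu|\leq n_0$, the spaces $\Ext^i_\cO(L(\mu),W(\lambda))$ and $\Ext^i_\cO(M(\lambda),L(\mu))$ are pure of weight $i$.
\end{prop}
\begin{proof}
The sheaf $\delta$ is neither a subobject nor a quotient of $F_n(B)$ for $n>1$. By \eqref{eq:stalk}, the same holds for $F_n(L(\mu))$ with $n>|\mu|$. Induction on $n$, using \eqref{eq:weil} and Lemma \ref{lem:pure} (3), shows that all these sheaves are pure of weight $0$.

Let $n=|\lambda|$, so that $F_n(W(\lambda))=\lambda\ot\delta$. The exact functor $F_n$ gives a morphism of cohomological functors of $N\in\cO_{\geq1}$,
$$\Ext^i_\cO(N,W(\lambda))\to\Hom(F_n(N),\lambda\ot\delta[i]),$$
which is compatible with $\Phi$ and $\sigma^*$. By \eqref{eq:stalk} it is bijective for $i=0$, and its target vanishes for $i>0$ on projective objects, as these are free over $B$. Hence it is always bijective, and Lemma \ref{lem:pure} (1) gives the first assertion. The second is proved in the same way, with injective objects.
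\end{proof}

\begin{lemma}\label{lem:shift}
There is a natural isomorphism $\Phi(N\sh1)\simeq(\Phi N)\sh1$. It can be chosen so that, for $|\lambda|<n_0$, the structure induced on $L(\lambda)\sh1$ again has weight $0$.
\end{lemma}
\begin{proof}
Put $N'=\one\sh1$. Consider the graded bialgebras in $\cV[x,y]$ whose components at $1,x,y$ are those defined by $B,N,N'$. They have the form $(\one\oplus Nx\oplus N'y\oplus N''xy)\#B$, and they correspond to the factorizations through $N''$ of the endomorphism $\id+c$ of $(N\ot N')\oplus(N'\ot N)$, where $c$ is now the braiding of $\cO$.

This category has an initial and a terminal object, and the morphism between them is $\id+c$. The double braiding with $N'$ is trivial, so the kernel is naturally $N\sh1$. Since $\Phi N'\simeq N'$, and $\Phi$ preserves initial objects, terminal objects and kernels, we obtain the natural isomorphism.

Let $N=L(\lambda)$ and $n=|\lambda|+1$. The $xy$-components of the $n$-th sheaves of the kernel, the initial object and the image form an exact sequence of Weil sheaves
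$$0\to\lambda\ot\delta\to F\to G\to0,$$
in which the first term has some weight $w$. The sheaf $F$ has no quotient $\delta$, so the sequence does not split geometrically. The sheaf $G$ has no quotient or subobject $\delta$, so it is pure of weight $0$ by Lemma \ref{lem:pure} (3). The class of the extension is fixed by Frobenius, and has weight $1+w$ by Lemma \ref{lem:pure} (1). Thus $w=-1$ for every $\lambda$, and it remains to multiply the natural isomorphism by a scalar.
\end{proof}

\subsection{The grading of the quantum double}

\begin{theorem}\label{thm:koszul}
The basic algebra $A$ of $\cZ$ admits a Koszul grading. Moreover,
\begin{equation}\label{eq:dim}
\dim\Ext^n_\cZ(\one,\one)=\sum_{i+j=n}\dim\Hom_\cV\big(\Tor_i^B(\one),\Cotor^j_B(\one)\big).
\end{equation}
\end{theorem}
\begin{proof}
Fix $r\geq1$. Up to a common shift, only finitely many pairs of simple objects have a non-zero term of total degree $\leq r+1$ in \eqref{eq:ss}. Shift these pairs into $\cO_{\geq1}$, and take $n_0$ larger than their degrees and than all the degrees $|\lambda|$ which contribute. By Proposition \ref{prop:pure}, the terms of total degree $n\leq r+1$ are pure of weight $n$. The differentials commute with $\Phi$. So \eqref{eq:ss} degenerates in degrees $\leq r$, and $\Ext^n_\cO$ between these simple objects is pure of weight $n$ for $n\leq r$. Taking $N=\one$, $N'=\one\sh m$ and summing over $m$, we get \eqref{eq:dim} from \eqref{eq:shapiro}.

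By Lemma \ref{lem:shift}, $\Phi$ extends to an autoequivalence of $\cO$ commuting with the shift. Let $P$ be the projective cover in $\cO$ of $\bigoplus_{|\lambda|=1}L(\lambda)$, so that $A=\bigoplus_m\Hom_\cO(P,P\sh m)$. Lifting the isomorphisms $\Phi L(\lambda)\simeq L(\lambda)$ to $P$, we get an automorphism $\varphi$ of $A$. It is trivial modulo the radical. By the normalization in Lemma \ref{lem:shift}, it acts with weight $n$ on $\Ext^n_A$ between simple modules, for $n\leq r$.

The case $n=1$ says that the eigenvalues of $\varphi$ on $\operatorname{rad}A/\operatorname{rad}^2A$ all have the same absolute value, different from $1$. Grouping the generalized eigenspaces of $\varphi$ by absolute value therefore identifies $A$ with the graded algebra of its radical filtration. For this grading $\Ext^n_A$ is concentrated in internal degree $n$, for $n\leq r$. The graded algebra does not depend on $r$, so it is Koszul.
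\end{proof}

\section{The $R$-matrix and the Yoneda algebra}\label{sec:reduced}

In this section $\cZ$ is any braided finite tensor category whose principal block is the category of modules over a basic Koszul algebra $A=A_0\oplus\cdots\oplus A_d$, $A_d\neq0$. Let $L$ be the sum of the simple objects of that block, and
$$E=\Ext^\bullet_\cZ(L,L),\qquad E_+=\bigoplus_{i>0}E_i,\qquad \widehat E=\prod_iE_i.$$
Modules over $E$ are right modules.

We recall some Koszul theory \cite[Section 2]{BGS}. The algebra $E$ is generated by $E_0$ and $E_1$. It acts by chain maps on the minimal projective resolution $P^\bullet$ and on the minimal injective resolution $I^\bullet$ of $L$. The complex
$$K=\bigoplus_{i,j}\Hom(P^{-j},I^i)=\bigoplus_{r=0}^dE\ot_{E_0}A_r^*\ot_{E_0}E,$$
graded by $r$, is the Koszul resolution of the bimodule $E$. In particular $E$ has global dimension $d$. Since projective objects of $\cZ$ are injective, $A$ is self-injective, and by \cite[Theorem 5.1]{MV}
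\begin{equation}\label{eq:gorenstein}
\Ext^i_E(E_0,E)=0\ \text{ for }i\neq d,\qquad E_+\cdot\Ext^d_E(E_0,E)=0.
\end{equation}

\subsection{Finiteness properties}

\begin{lemma}\label{lem:PI}
The algebra $E$ satisfies a polynomial identity.
\end{lemma}
\begin{proof}
We have $E=\Ext^\bullet(\one,Y)$ for the algebra $Y=L\ot L^*$, and a product $x_1\cdots x_n$ is the image of $x_1\ot\cdots\ot x_n$ under the multiplication $Y^{\ot n}\to Y$. Let the $x_i$ be homogeneous and let $\pi$ be a permutation. By naturality of the braiding,
$$x_{\pi(1)}\cdots x_{\pi(n)}=\pm f_\pi\circ(x_1\ot\cdots\ot x_n).$$
Here $f_\pi:Y^{\ot n}\to Y$ is a braid followed by the multiplication, and the sign depends only on $\pi$ and the parities of the $x_i$.

So $\sum_\pi a_\pi x_{\pi(1)}\cdots x_{\pi(n)}$ is an identity as soon as the $n!$ scalars $a_\pi$ satisfy $2^n\dim\Hom(Y^{\ot n},Y)$ homogeneous linear equations. This number is at most $2^n\FP(Y)^{n+1}$, which is less than $n!$ for large $n$.
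\end{proof}

Call a simple $E$-module \emph{trivial} if $E_+$ annihilates it.

\begin{lemma}\label{lem:separate}
Let $S$ be a finite-dimensional non-trivial simple $E$-module. Then $\Tor^E_\bullet(S,E_0)$, $\Ext_E^\bullet(S,E_0)$ and $\Ext_E^\bullet(E_0,S)$ vanish.
\end{lemma}
\begin{proof}
Replace $S$ by $S\ot\ku[\Z/2]$, so that it is graded modulo $2$. We still have $SE_+=S$. The complex $C=S\ot_EK\ot_E\widehat E$ consists of finitely generated projective $\widehat E$-modules, in homological degrees $0,\dots,d$. Let $H$ be its homology.

We first show that an ideal of finite codimension in $E$ annihilates $H$. Regard $U=S\ot_EI^\bullet$ as a $2$-periodic complex of injective objects of $\cZ$. By the description of $K$, the complex $\Hom^\bullet(P^\bullet,U)$, folded modulo $2$, is $C$. Hence, in the unbounded derived category,
$$H=\bigoplus_{i\in\Z/2}\Hom(L,U[i])=\bigoplus_{i\in\Z/2}\Hom(\one,U\ot L^*[i]).$$
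An element of $E_1$ gives an extension $0\to L^*\to Y\to L^*\to0$. It acts on $H$, up to sign, by the connecting map of
$$0\to U\ot L^*\to U\ot Y\to U\ot L^*\to0.$$
All terms are injective, so this sequence has a $2$-periodic termwise splitting, and the connecting map is a $2$-periodic chain map. As $E_0$ and $E_1$ generate $E$, every element of $E$ acts on the two components of $H$ through $2$-periodic chain maps of $U\ot L^*$. These maps form a finite-dimensional space. So the annihilator $\fa$ of $H$ has finite codimension.

The chain of ideals $\fa+E_+^m$ stabilizes, so for some $n$ the ideal $E_+^n$ lies in the closure of $\fa$ in $\widehat E$. The terms of $C$ are linearly compact and the differentials are continuous, so the boundaries are closed. It follows that $HE_+^n=0$.

Suppose $H\neq0$, and let $r$ be maximal with $H_r\neq0$. Then $\Hom_E(E_0,H_r)\neq0$, so $R\Hom_E(E_0,C)$ has non-zero cohomology in degree $-r$. On the other hand, \eqref{eq:gorenstein} also holds with coefficients in $\widehat E$, so this complex has no cohomology in negative degrees. Thus $r=0$. But $H_0/H_0E_+=S/SE_+=0$ and $H_0E_+^n=0$, whence $H_0=0$, a contradiction.

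Therefore $C$ is contractible. So is $C\ot_{\widehat E}E_0$, which computes $\Tor^E_\bullet(S,E_0)$. The second vanishing follows by linear duality. The third follows from \eqref{eq:gorenstein}, which gives $\Ext^i_E(E_0,S)=\Tor_{d-i}^E(S,\Ext^d_E(E_0,E))$.
\end{proof}

A finitely generated graded $E$-module $N$ is \emph{perfect} if $\Tor^E_\bullet(N,E_0)$ is finite-dimensional. Equivalently, it has a finite resolution by finitely generated graded projective modules. If two terms of a short exact sequence are perfect, so is the third.

\begin{prop}\label{prop:perfect}
Every finitely generated graded $E$-module is perfect.
\end{prop}
\begin{proof}
Call a graded ideal $\fa$ \emph{good} if all finitely generated graded $E/\fa$-modules are perfect over $E$. Then $\fa$ is finitely generated as a right ideal, and $E/\fa$ is graded right Noetherian. If $\fa$ and $\fb$ are good, so is $\fa\fb$, as one sees from the sequence $0\to N\fa\to N\to N/N\fa\to0$.

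Suppose that $0$ is not good. Since good ideals are finitely generated, Zorn's lemma gives a graded ideal which is maximal among those that are not good. It is prime. Let $\Lambda$ be the quotient of $E$ by it. By Lemma \ref{lem:PI}, $\Lambda$ is a finitely generated prime algebra with a polynomial identity.

Let $C$ be the algebra generated by the reduced traces $\tr(x)$, $x\in\Lambda$, and let $T=\Lambda C$ be the trace ring. Then $C$ is finitely generated, $T$ is a finite $C$-module, and the largest ideal $\fc$ of $T$ contained in $\Lambda$ is non-zero \cite[13.9.6, 13.9.11]{MR}. All these objects are graded. The center $Z$ of $T$ is finite over $C$, and $Z_0=\ku$.

Let $\fn\neq Z_+$ be a maximal ideal of $Z$. We claim that the $E$-modules $T/\fn^mT$ have no trivial composition factor. By Lemma \ref{lem:separate}, each of them is uniquely the direct sum of a module with only trivial factors and a module with none. The summands are stable under left multiplication and under $Z$, so they are ideals. Passing to the limit, we get a central idempotent of $T\ot_Z\widehat Z_\fn$. The center of this ring is the local ring $\widehat Z_\fn$, so the idempotent is $0$ or $1$.

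Suppose all the factors are trivial, and let $x\in\Lambda$ be homogeneous of positive degree. Then $x^i\in\fn T$, and so $\tr(x^i)\in\fn$, for all large $i$. In characteristic zero this forces all the roots of the reduced characteristic polynomial of $x$ modulo $\fn$ to vanish, so $\tr(x)\in\fn$. Then $C_+\subset\fn$ and $\fn=Z_+$, a contradiction. The claim follows.

Let $N$ be a finitely generated graded $T$-module. Then $N\ot_EK\ot_EE_0$ is a complex of finite $Z$-modules. By the claim and Lemma \ref{lem:separate}, it is exact modulo every power of every $\fn\neq Z_+$. So its homology is supported at $Z_+$, hence finite-dimensional, and $N$ is perfect.

Finally, let $N$ be a graded submodule of a graded free $\Lambda$-module of finite rank. We have $N\fc\subset N\subset NT$. The outer terms are finitely generated $T$-modules, hence perfect. So $NT/N\fc$ is a finitely generated $\Lambda/\fc$-module. The preimage of $\fc$ in $E$ is good, so $N/N\fc$ is perfect, and therefore so is $N$. It follows that all finitely generated graded $\Lambda$-modules are perfect, contrary to the choice of $\Lambda$.
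\end{proof}

\subsection{Traces and nilpotent classes}

\begin{theorem}\label{thm:reduced}
The ring $\Ext^\bullet_\cZ(\one,\one)$ is reduced, and vanishes in odd degrees.
\end{theorem}
\begin{proof}
The functor $\Ext^\bullet(L,-)$ identifies the finite sums of shifts of summands of $L$ in $D^b(\cZ)$ with the finitely generated graded projective $E$-modules. An endomorphism of degree $n$ of such a module is thus a morphism $f:Y\to\one[n]\ot Y$. The braiding defines its trace,
$$\Tr(f)=\big(\id\ot(\operatorname{ev}_Y\circ c_{Y,Y^*})\big)\circ(f\ot\id_{Y^*})\circ\operatorname{coev}_Y\ \in\ \Ext^n_\cZ(\one,\one).$$
By naturality, $\Tr(fg)=\Tr(gf)$ whenever $g$ has degree $0$. For chain maps of bounded complexes of such modules, define $\Tr$ as the alternating sum. It has the same property, and it vanishes on null-homotopic maps.

Let $s\in\Ext^n_\cZ(\one,\one)$ satisfy $s^2=0$. It acts on the projective module $P=\Ext^\bullet(L,\one)$, with trace $s$. Let $N\subset P$ be the kernel. As $s^2=0$, the action factors as
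$$P\xrightarrow{\ g\ }P/N\xrightarrow{\ f\ }N\xrightarrow{\ h\ }P,$$
where $g$ and $h$ have degree $0$ and $gh=0$. The modules $P/N$ and $N$ are perfect by Proposition \ref{prop:perfect}. Replacing them by finite projective resolutions, and the maps by their lifts, we get
$$s=\Tr(hfg)=\Tr(fgh)=0.$$
So the ring has no non-zero homogeneous nilpotent element, and it is reduced. It is also graded commutative. Hence a class of odd degree has square zero, and vanishes.
\end{proof}

\section{Finite tensor categories with the Chevalley property}\label{sec:main}

\subsection{Connected Hopf algebras in braided fusion categories}

\begin{theorem}\label{thm:parity}
Let $B$ be a finite Nichols algebra in a braided fusion category $\cV$, and $\cZ$ the category of Yetter-Drinfeld modules over $B$. Then $\Ext^\bullet_\cZ(\one,\one)$ is reduced and concentrated in even degrees, and
$$\Hom_\cV\big(\Tor_i^B(\one),\Cotor_B^j(\one)\big)=0\qquad\text{whenever $i+j$ is odd.}$$
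\end{theorem}
\begin{proof}
By Theorem \ref{thm:koszul}, Theorem \ref{thm:reduced} applies to $\cZ$. The last assertion follows from \eqref{eq:dim}.
\end{proof}

We need two cases, which by \eqref{eq:low} read
\begin{equation}\label{eq:two}
\Hom_\cV(\Tor_2^B(\one),V)=0,\qquad \Hom_\cV(\Tor_3^B(\one),\one)=0.
\end{equation}
The first says that the minimal relations and the generators of $B$ have no simple constituent in common. A coalgebra in $\cV$ is \emph{connected} if its coradical is $\one$.

\begin{theorem}\label{thm:connected}
Every finite pre-Nichols algebra in $\cV$ is a Nichols algebra. More generally, every connected bialgebra $R\in\cV$ is isomorphic to the Nichols algebra of its primitive subobject.
\end{theorem}
\begin{proof}
Let $R$ be a finite pre-Nichols algebra of $V$, and suppose that $R\to\cB(V)$ has a non-zero kernel. Let $U$ be a simple subobject of the lowest component of the kernel. It is primitive, and by \eqref{eq:low} it is a constituent of $\Tor_2^{\cB(V)}(\one)$.

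Filter $R$ by the powers of $\one\oplus V\oplus U$. The associated graded bialgebra is a finite pre-Nichols algebra of $V\oplus U$, so $B=\cB(V\oplus U)$ is finite. Since $\cB(V)$ is a retract of $B$, the object $U$ is a constituent of $\Tor_2^B(\one)$. This contradicts \eqref{eq:two} for $B$.

Now let $R$ be connected, with primitive subobject $V$. The graded bialgebra $\gr R$ of the coradical filtration is dual to a finite pre-Nichols algebra, so $\gr R=\cB(V)$. In particular the bialgebra map $T(V)\to R$ is onto. Write $\cB(V)=T(V)/I$, and suppose that $I_m$ maps to zero for $m<n$. Then the image of $I_n$ is primitive, and we obtain a morphism $\Tor_2^{\cB(V)}(\one)_n\to V$. It vanishes by \eqref{eq:two}. By induction $R$ is a quotient of $\cB(V)$, and the two objects have the same length.
\end{proof}

\subsection{The structure theorem}

Let $\cC_0$ be a fusion category and $\cV$ its center. For a coalgebra $R\in\cV$, let $\cC_0^R$ be the category of $R$-comodules in $\cC_0$. Through the half-braiding of $R$ it is a $\cC_0$-bimodule category. It is a tensor category if $R$ is a Hopf algebra.

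\begin{lemma}\label{lem:retract}
Let $\mathcal M$ be a finite $\cC_0$-bimodule category whose semisimple objects form a copy of the regular bimodule $\cC_0$. The identity of $\cC_0$ extends to an exact bimodule functor $\omega:\mathcal M\to\cC_0$, uniquely up to isomorphism. This functor identifies $\mathcal M$ with $\cC_0^R$ for a connected coalgebra $R\in\cV$.
\end{lemma}
\begin{proof}
The category $\cC_0$ is an invertible bimodule between $\cC_0\boxtimes\cC_0^{\mathrm{op}}$ and $\cV$ \cite[Section 4]{ENO2}. Taking bimodule functors from $\cC_0$ therefore translates the first assertion into the same one for a finite $\cV$-module category $\mathcal M'\supset\cV$. The socle of a bimodule functor $\cC_0\to\mathcal M$ is a bimodule subfunctor, so all the simple objects of $\mathcal M'$ lie in $\cV$.

The exact module functors $\omega:\mathcal M'\to\cV$ are the left adjoints of the functors $Y\mapsto Y\ot I$ with $I$ injective. Such a functor extends the identity exactly when the socle of $I$ is $\one$. So existence and uniqueness follow from those of the injective hull of $\one$.

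The functor $\omega$ kills no simple object, so it is faithful and comonadic. Its comonad is a bimodule endofunctor of $\cC_0$, that is, a coalgebra $R\in\cV$. All the simple comodules are trivial, so $R$ is connected.
\end{proof}

\begin{theorem}\label{thm:chevalley}
Let $\cC$ be a finite tensor category with the Chevalley property, and $\cC_0$ its subcategory of semisimple objects. There is an object $V$ in the center of $\cC_0$, with finite Nichols algebra, such that $\cC$ is tensor equivalent to $\cC_0^{\cB(V)}$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:retract}, $\cC=\cC_0^R$ as a bimodule category, with forgetful functor $\omega$. The $n$-th tensor power of $\cC$ over $\cC_0$ is then $\cC_0^{R^{\ot n}}$. The tensor product of $\cC$ gives a bimodule functor $\cC\boxtimes_{\cC_0}\cC\to\cC$. It is exact, because $\ot$ is biexact and the relative tensor product consists of the modules over a separable algebra in $\cC\boxtimes\cC$.

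The uniqueness in Lemma \ref{lem:retract} now gives an isomorphism of balanced bimodule functors
$$\gamma:\omega(M)\ot\omega(N)\to\omega(M\ot N).$$
Composing with automorphisms of $\omega$, we may assume that $\gamma$ is the identity when $M$ or $N$ is $\one$. Through $\gamma$, the tensor product is corestriction along a unital coalgebra map $m:R\ot R\to R$, and the associator is given by a normalized convolution invertible morphism $\alpha:R^{\ot3}\to\one$. They satisfy
\begin{gather*}
m(\id\ot m)*\alpha=\alpha*m(m\ot\id),\\
\alpha(\id\ot\id\ot m)*\alpha(m\ot\id\ot\id)=(\eps\ot\alpha)*\alpha(\id\ot m\ot\id)*(\alpha\ot\eps),
\end{gather*}
where $\eps$ is the counit. The map $m$ respects the coradical filtration, and by the first equation $\gr R$ is a bialgebra. By Theorem \ref{thm:connected}, $\gr R=\cB(V)$, where $V$ is the primitive subobject of $R$.

We remove $\alpha$ as in \cite{EG,AAM}. Suppose $\alpha\neq\eps$, and let $n\geq1$ be the first step of the filtration of $R^{\ot3}$ on which they differ. Their difference induces a morphism $\bar\alpha:(\cB(V)^{\ot3})_n\to\one$. The second equation says that $\bar\alpha$ is a $3$-cocycle on the normalized bar complex of $\cB(V)$. By \eqref{eq:two}, it is the coboundary of some $\bar g$ of degree $n$.

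As $\cV$ is semisimple, $\bar g$ lifts to a normalized morphism $g:R\ot R\to\one$ which vanishes below step $n$. Modify $\gamma$ by $\eps\pm g$. This leaves $\gr R$ unchanged, and for the appropriate sign the new $\alpha$ agrees with $\eps$ on step $n$. The filtration is finite, so after finitely many repetitions $\alpha=\eps$.

Then $R$ is a connected bialgebra, and $\cC\simeq\cC_0^R$ as tensor categories. By Theorem \ref{thm:connected}, $R\simeq\cB(V)$.
\end{proof}

\begin{coro}\label{coro:egno}
Every finite tensor category with the Chevalley property, in particular every pointed one, is tensor generated by objects of length two. There are only finitely many such categories of bounded Frobenius-Perron dimension, up to tensor equivalence.
\end{coro}
\begin{proof}
Let $B=\cB(V)$ be as in Theorem \ref{thm:chevalley}. Every comodule embeds in $Y\ot B$ for some $Y\in\cC_0$, and $B$ is a quotient of a tensor power of its subcomodule $\one\oplus V$. The latter is the sum of the subcomodules $\one\oplus Y'$, where $Y'$ runs over the simple subobjects of $V$ in $\cC_0$. These have length two, and any simple object is a subobject of an object of length two. This proves the first assertion.

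For the second, $\FP(\cC)=\FP(\cC_0)\FP(B)$. A bound on this number leaves finitely many fusion rings, hence finitely many $\cC_0$ by Ocneanu rigidity \cite{ENO1}, and finitely many $V$ for each of them.
\end{proof}

\begin{example}
Let $\cV$ be the category of Yetter-Drinfeld modules over a cyclic group of order $N>1$, and $V=\ku v$ a line whose braiding is a primitive $N$-th root of unity. Then $B=\ku[v]/(v^N)$, and $\cZ$ is the category of modules over the quantum double of a Taft algebra. Both $\Tor_i^B(\one)$ and $\Cotor^i_B(\one)$ are isomorphic to $\one$ for even $i$, and to $V$ for odd $i$. By \eqref{eq:dim},
$$\dim\Ext_\cZ^{2n}(\one,\one)=2n+1,\qquad \Ext_\cZ^{2n+1}(\one,\one)=0.$$
This is the Hilbert function of the nilpotent cone of $\mathfrak{sl}_2$, in agreement with \cite{GK}.

The hypothesis on the field cannot be dropped. In characteristic $p$, the Nichols algebra of $V=\one$ is $\ku[v]/(v^p)$. Its relation is isomorphic to its generator, and $\ku[v]/(v^{p^2})$ is a finite pre-Nichols algebra which is not a Nichols algebra.
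\end{example}

\end{document}
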